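\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Nearly smallest counterexamples to the weak Hedetniemi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hedetniemi's conjecture asserted that $\chi(G\times H)=\min\{\chi(G),\chi(H)\}$. Shitov disproved it, and Raanes recently showed that the left side can stay bounded while the right side tends to infinity. Raanes' proof does not estimate the orders of the graphs. For graphs on at most $N$ vertices, the fractional version of the conjecture implies that the two sides differ by a factor $O(\log N)$. We prove that this bound is almost attained, even by products of bounded chromatic number. For every $n$ there are graphs $G$ and $H$ with $2^{O(n\log^2n)}$ vertices such that $\chi(G),\chi(H)\ge n$ and $\chi(G\times H)\le 7$, whereas any such pair needs $2^{\Omega(n)}$ vertices. Hence the largest factor by which Hedetniemi's conjecture fails on $N$-vertex graphs is $(\log N)^{1-o(1)}$. The graph $G$ can be chosen so that its fractional chromatic number, and even its vector chromatic number, is at least $n$.
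\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple, $[k]=\{1,\ldots,k\}$, and logarithms are to base $2$. The vertices of the \emph{product} $G\times H$ are the pairs $(x,y)\in V(G)\times V(H)$. Two pairs $(x,y)$ and $(x',y')$ are adjacent when $xx'\in E(G)$ and $yy'\in E(H)$. Both projections are homomorphisms, so $\chi(G\times H)\le\min\{\chi(G),\chi(H)\}$. The following statement was proposed in 1966 \cite{Hed}.

\begin{conjecture}[Hedetniemi]\label{conj}
All graphs $G$ and $H$ satisfy $\chi(G\times H)=\min\{\chi(G),\chi(H)\}$.
\end{conjecture}

El-Zahar and Sauer \cite{ES} verified this for $3$-colourable products. Zhu \cite{Zfrac} proved the corresponding identity for the fractional chromatic number $\chi_f$. In 2019 Shitov \cite{Shitov} found counterexamples of enormous size, and later work went in two directions.

One direction asks how small a counterexample can be. Zhu \cite{Zsmall} gave one with a $125$-colourable product and factors of orders $3403$ and $10501$. The number of colours was then lowered to $13$ by Tardif \cite{T13}, to $5$ by Wrochna \cite{W}, and to $4$ by Tardif \cite{T4}.

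The other direction asks how badly the equality can fail. Tardif and Zhu \cite{TZ} made the difference between the two sides unbounded. He and Wigderson \cite{HW} kept their ratio away from $1$ for large chromatic numbers, and Zhu \cite{ZPR} raised this ratio to $2-o(1)$. The \emph{weak Hedetniemi conjecture}, which goes back to Poljak and R\"odl \cite{PR}, said that $\chi(G\times H)$ at least tends to infinity with $\min\{\chi(G),\chi(H)\}$. In a recent preprint, Raanes \cite{R} refuted it with $4$-colourable products of graphs of arbitrarily large chromatic number. That proof uses an existence theorem for equivariant maps between spheres, followed by compactness arguments, and it states no bound on the number of vertices.

The two directions meet in one question: how badly can Conjecture \ref{conj} fail on graphs of a given order? Let
\[
\rho(N)=\max\left\{\frac{\min\{\chi(G),\chi(H)\}}{\chi(G\times H)}:\ 1\le |V(G)|,|V(H)|\le N\right\}.
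\]
Zhu's fractional identity and the greedy covering bound of Lov\'asz \cite{Lov} give $\rho(N)=O(\log N)$. Raanes' theorem gives $\rho(N)\to\infty$. We show that the upper bound is close to the truth.

\begin{theorem}\label{main}
There is a constant $C$ such that for every $n\ge2$ there are graphs $G$ and $H$, each with at most $2^{Cn\log^2n}$ vertices, for which
\[
\chi(G)\ge\chi_f(G)\ge n,\qquad \chi(H)\ge n,\qquad \chi(G\times H)\le 7.
\]
\end{theorem}

\begin{corollary}\label{cor}
There is a constant $a>0$ such that for all large $N$,
\[
\frac{a\log N}{(\log\log N)^2}\le\rho(N)\le 1+\log N .
\]
\end{corollary}

Only the logarithmic factors in the exponent of Theorem \ref{main} are open to improvement. By Lemma \ref{lower} below, if $\chi(G),\chi(H)\ge n$ and $\chi(G\times H)\le7$, then one factor has at least $2^{n/7-1}$ vertices. If also $\chi_f(G)\ge n>7$, then $H$ has at least $(n/7)^{n/7-1}$ vertices.

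As in Shitov's construction, $G$ has large girth and large fractional chromatic number. We obtain it by Erd\H{o}s' deletion method \cite{Erdos} from a random subgraph of a blow-up, in the manner of Ne\v{s}et\v{r}il and R\"odl \cite{NR}. As in Raanes' construction, one factor is a graph of Borsuk type. Ours is built from sign patterns of polynomials, a device familiar from the colouring of Kneser and Schrijver graphs (see \cite{Mat}). The colouring of the product is given by a formula, and the only topology needed is the Borsuk--Ulam theorem.

\section{Lower bounds on the order}

A colouring of $G\times H$ splits into a part that properly colours pieces of $G$ and a part that properly colours pieces of $H$. This splitting comes from work on the fractional version of the conjecture \cite{Thalf,Zfrac}. We give the short deduction of the bounds quoted above.

\begin{lemma}\label{lower}
Suppose that $G$ and $H$ have at most $N$ vertices and $\chi(G\times H)\le c$.
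\begin{enumerate}
\item[(a)] We have $\min\{\chi(G),\chi(H)\}\le c(1+\log N)$.
\item[(b)] If $\chi_f(G)\ge rc$ with $r>1$, then $\chi(H)\le c(1+\log N/\log r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi$ be a proper $c$-colouring of $G\times H$. Call $(x,y)$ \emph{isolated} if $\Psi(x',y)\neq\Psi(x,y)$ for every neighbour $x'$ of $x$. For fixed $y$, the map $\Psi(\cdot,y)$ properly colours the vertices $x$ for which $(x,y)$ is isolated. For fixed $x$, the map $\Psi(x,\cdot)$ properly colours the vertices $y$ for which $(x,y)$ is not isolated. Indeed, if $\Psi(x',y)=\Psi(x,y)$ with $xx'\in E(G)$, then $\Psi(x,y')\ne\Psi(x,y)$ for every neighbour $y'$ of $y$.

Suppose that a random vertex $x$ of $G$ makes $(x,y)$ isolated with probability at most $1/r$, for every $y$. Take $\lfloor\log N/\log r\rfloor+1$ independent samples of $x$. With positive probability every $y$ forms a non-isolated pair with some sample. Hence $\chi(H)\le c(1+\log N/\log r)$.

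By linear programming duality, some distribution on $V(G)$ gives every independent set probability at most $1/\chi_f(G)$. This proves (b). For (a), the minimax theorem leaves two possibilities. Either the previous paragraph applies with $r=2$, or a random vertex $y$ of $H$ makes $(x,y)$ isolated with probability at least $1/2$, for every $x$. In the second case the same sampling argument bounds $\chi(G)$.
\end{proof}

\section{Construction of the counterexamples}

We first describe the idea. Each vertex of $G$ carries a word. Each vertex of $H$ gives signs to the words, with few sign changes in lexicographic order, and adjacent vertices of $H$ give nearly opposite signs. The sign takes care of those edges of $G$ whose ends lie in a common block of constant sign. One parity bit takes care of most other edges. This uses four colours. The remaining edges are covered by a set of vertices that induces a forest, and this forest receives three more colours. The forest depends on the vertex of $H$, and we make its colouring vary slowly by averaging.

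Let $s\ge1$ and $m\ge2$ be integers. They control $\chi_f(G)$ and $\chi(H)$, respectively. Put
\begin{gather*}
q=32m\cdot4^{5s},\qquad L=(2q)^s,\qquad T=16L^{2m},\\
M=\lceil\log T\rceil,\qquad J=12mM,\qquad R=J+3 .
\end{gather*}
The elements of $W=[2q]^s$ are called \emph{words}, so there are $L$ words. For $w\in W$ and $i\in[s]$, the sequence $w|_i=(w_1,\ldots,w_i)$ is a \emph{prefix} of $w$. The \emph{block} of a prefix $u$ is the set of words that begin with $u$. Each block is an interval in the lexicographic order.

Two words $w,w'$ form an \emph{admissible pair of level $i$} if they first differ in position $i$ and the letters $w_i,w'_i$ have different parities. For such a pair let
\[
P(w,w')=2^s q^{-(s-i+1)},
\]
and let $P(w,w')=0$ for all other pairs. Each word lies in $q(2q)^{s-i}$ admissible pairs of level $i$, so
\begin{equation}\label{degree}
\sum_{w'}P(w,w')=2^s(2^s-1)\le 4^s-1 .
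\end{equation}

Let $V=W\times[T]$ and $v=|V|=TL$. The word of $x=(w,t)\in V$ is $w(x)=w$. Notions defined for words are applied to elements of $V$ through their words.

Let $F$ be a graph on a subset of $V$ whose edges are admissible pairs, and let $U$ be a set of prefixes. We say that a vertex $x$ of $F$ is \emph{touched} by $U$ if
\begin{itemize}
\item $w(x)\in U$, or
\item for some $i$, there is an edge $xx'$ of $F$ of level $i$ with $w(x')|_i\in U$.
\end{itemize}
Write $X_F(U)$ for the set of touched vertices. It can only grow when $U$ or $F$ grows. For $Z\subseteq W$, let $\overline Z$ be the set of all prefixes of words in $Z$.

\begin{lemma}\label{G}
There is a graph $G$ on at least $3v/4$ elements of $V$, all of whose edges are admissible pairs, with the following properties.
\begin{enumerate}
\item[(1)] Every independent set of $G$ has fewer than $2v/2^s$ vertices.
\item[(2)] For every set $Z$ of at most $2m$ words, $X_G(\overline Z)$ induces a forest that has no path with $M$ edges.
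\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the random graph on $V$ in which each pair $xx'$ is an edge with probability $p(x,x')=P(x,x')/T\le1$, independently of all other pairs.

\medskip
\noindent\emph{Independent sets.}
We use an auxiliary random set $K\subseteq V$. For every sequence $u$ of fewer than $s$ letters, including the empty one, pick one odd and one even letter of $[2q]$, uniformly and independently. Call a word chosen if each of its letters is one of the two letters picked for the sequence preceding it. Exactly $2^s$ words are chosen, and any two of them form an admissible pair. For each chosen word $w$, put $(w,t)$ into $K$ for an independent uniform $t\in[T]$.

We have $\Pr(x\in K)=1/(Tq^s)=2^s/v$. An admissible pair of level $i$ lies in $K$ with probability $T^{-2}q^{-s}q^{-(s-i+1)}$. Therefore
\begin{equation}\label{clique}
p(x,x')=v\Pr(x,x'\in K)\qquad\text{for all }x\neq x'.
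\end{equation}
Let $A\subseteq V$ with $|A|\ge2v/2^s$. Then $\mathbb E|A\cap K|\ge2$. Since $\binom k2\ge k-1$ for all integers $k\geq 0$,
\[
\sum_{\{x,x'\}\subseteq A}p(x,x')=v\,\mathbb E\binom{|A\cap K|}2\ge v .
\]
So $A$ is independent in $F$ with probability at most $e^{-v}$. The probability that some such $A$ is independent is at most $(2/e)^v$.

\medskip
\noindent\emph{Touched vertices.}
By monotonicity it is enough to consider sets $Z$ of exactly $2m$ words. Fix such a set. An ordered admissible pair $(w,w')$ of level $i$ is \emph{rare} if $w'|_i\in\overline Z$. Thus $x$ is touched by $\overline Z$ if and only if $w(x)\in Z$ or $F$ has an edge $xx'$ with $(x,x')$ rare.

Let $\eta=(2\cdot4^s)^{-4}$. For each $w$ there are at most $2m(2q)^{s-i}$ rare pairs $(w,w')$ of level $i$, so
\begin{equation}\label{rare}
\sum_{w':\,(w,w')\text{ rare}}P(w,w')\le\frac{2m\cdot4^s}{q}=\eta .
\end{equation}
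Define $Q(w,w')=P(w,w')/\eta$ if $(w,w')$ is rare, and $Q(w,w')=P(w,w')$ otherwise. By (\ref{degree}) and (\ref{rare}),
\begin{equation}\label{Q}
\sum_{w'}Q(w,w')\le4^s .
\end{equation}

Let $x_0,\ldots,x_\ell$, with $\ell\geq1$, list a path or a cycle of admissible pairs, where $x_\ell=x_0$ for a cycle. Let $b$ be the number of rare pairs $(x_{k-1},x_k)$. We consider only lists in which at most $b$ of the reversed pairs $(x_k,x_{k-1})$ are rare. Every path and every cycle has such a list.

At most $2b$ of the $\ell$ edges are rare in one or both directions. Hence at least $\ell-4b$ vertices of the list lie on no such edge. Let $x$ be one of these vertices. Then $w(x)\notin Z$, since otherwise every admissible pair ending in $x$ would be rare. If the list is an induced path or cycle of $F$ inside $X_F(\overline Z)$, then $F$ must therefore have an edge $xx'$ with $(x,x')$ rare and $x'$ outside the list. By (\ref{rare}), this has probability at most $\eta$.

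For different vertices $x$, these events depend on disjoint sets of pairs, and none of them depends on a pair inside the list. So the list is an induced path or cycle inside $X_F(\overline Z)$ with probability at most
\[
\eta^{\max\{0,\ell-4b\}}\prod_{k=1}^\ell\frac{P(x_{k-1},x_k)}T
\ \le\ \eta^{\ell/4}\,T^{-\ell}\prod_{k=1}^\ell Q(x_{k-1},x_k).
\]
Here we used $\max\{0,\ell-4b\}\ge\ell/4-b$.

A sequence of words corresponds to at most $T^\ell$ lists of cycles and at most $T^{\ell+1}$ lists of paths. We sum over all sequences of words, using (\ref{Q}) and $4^s\eta^{1/4}=1/2$. The expected number of induced cycles inside $X_F(\overline Z)$ is at most $\sum_{\ell\ge3}L2^{-\ell}\le L$. The expected number of induced paths with $M$ edges is at most $TL2^{-M}\le L$.

There are at most $L^{2m}$ choices of $Z$. The expected total number of these cycles and paths is thus at most $2L^{2m+1}=v/8$, and with probability at least $1/2$ the total is at most $v/4$. As $(2/e)^v<1/2$, some outcome $F$ has this property and also satisfies (1).

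Delete one vertex from each of these cycles and paths, and let $G$ be the resulting induced subgraph of $F$. For every $Z$, the set $X_G(\overline Z)\subseteq X_F(\overline Z)$ contains no induced cycle, so it induces a forest. All paths in a forest are induced, so (2) holds.
\end{proof}

Fix $G$ as in Lemma \ref{G}. Identify $W$ with $[L]$ by means of the lexicographic order. Let $H$ be the graph whose vertices are the maps $y:W\to\{-R,\ldots,R\}$ such that
\begin{enumerate}
\item[(i)] $|y(w)|<R$ for at most $m$ words $w$;
\item[(ii)] $y(w)y(w+1)<0$ for at most $m$ words $w<L$.
\end{enumerate}
Two vertices $y,y'$ are adjacent if
\[
|y(w)+y'(w)|\le1\qquad\text{for all }w\in W.
\]
Since $L>m$, every vertex takes a value $\pm R$, so $H$ has no loops.

\begin{theorem}\label{general}
We have $\chi_f(G)\ge2^{s-2}$, $\chi(H)\ge m+2$ and $\chi(G\times H)\le7$. Both graphs have $2^{O(ms(s+\log m))}$ vertices.
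\end{theorem}

\begin{proof}
By Lemma \ref{G}, $\chi_f(G)\ge|V(G)|/\alpha(G)>\frac38\cdot2^s$.

Next we count vertices. The graph $G$ has at most $16L^{2m+1}$ of them. A vertex $y$ of $H$ satisfies $y(w)\neq y(w+1)$ for at most $3m$ words $w$. It is therefore described by the starting points and values of at most $3m+1$ intervals, and $|V(H)|\le(L(2R+1))^{3m+1}$. We have $R=O(m^2\log L)$ and $m\le L$, so both orders are $L^{O(m)}$. Finally, $\log L=s(10s+6+\log m)$.

\medskip
Now we bound $\chi(H)$. Regard the sphere $S^m$ as the set of real polynomials $g$ of degree at most $m$ whose coefficient vector has length $1$. No such polynomial vanishes at $m+1$ points. By compactness there is $\gamma>0$ such that every $g\in S^m$ has $|g(w)|<\gamma$ for at most $m$ values $w\in[L]$. Let $y_g(w)$ be an integer nearest to
\[
R\cdot\max\{-1,\min\{1,g(w)/\gamma\}\}.
\]
Then $y_g$ satisfies (i). It satisfies (ii) because $g$ has at most $m$ roots. If $g'$ is close enough to $-g$, then $|y_g(w)+y_{g'}(w)|<2$ for all $w$, so $y_g$ and $y_{g'}$ are adjacent.

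Suppose that $H$ has a proper $(m+1)$-colouring, and give $g$ the colour of $y_g$. The closures of the colour classes are $m+1$ closed sets covering $S^m$. By the Lusternik--Schnirelmann form of the Borsuk--Ulam theorem \cite{Mat}, one of them contains two antipodal points. This gives two adjacent vertices of $H$ with the same colour, a contradiction.

\medskip
It remains to colour $G\times H$. For $y\in V(H)$ and $0\le j\le R-1$, call a prefix \emph{$j$-settled} if $y>j$ on its whole block or $y<-j$ on its whole block. Let $U_j(y)$ be the set of prefixes that are not $j$-settled, and put
\[
X_j(y)=X_G(U_j(y)).
\]
Both sets increase with $j$.

\begin{observation}\label{forest}
Each $X_j(y)$ induces a forest that has no path with $M$ edges.
\end{observation}

Indeed, let $Z$ consist of the at most $2m$ words counted in (i) and (ii). A block is an interval, so if it misses $Z$, then $y$ is constantly $R$ or constantly $-R$ on it. Hence $U_j(y)\subseteq\overline Z$, and Lemma \ref{G}(2) applies.

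\begin{observation}\label{stable}
Let $yy'\in E(H)$. Then $U_j(y')\subseteq U_{j+1}(y)$ for $0\le j\le R-2$. Moreover, $X_j(y')=X_j(y)$ for all but at most $2m$ values $j\in\{2,\ldots,J+1\}$.
\end{observation}

The first statement holds because $y(w)>j+1$ implies $y'(w)<-j$, and likewise with the signs reversed. Applying it in both directions gives
\[
U_{j-1}(y)\subseteq U_j(y')\subseteq U_{j+1}(y)\qquad(2\le j\le J+1=R-2).
\]
So $U_j(y')=U_j(y)$ whenever $U_{j-1}(y)=U_{j+1}(y)$. If $U_k(y)\ne U_{k+1}(y)$, where $k\le R-2$, then $|y(w)|=k+1<R$ for some $w$. By (i), this happens for at most $m$ values of $k$. Each of them spoils at most two values of $j$, which proves the second statement.

\medskip
Fix an orientation of the edges of $G$ and a linear order on its vertices. If $X\subseteq V(G)$ induces a forest, let $h_X:X\to\mathbb Z$ be the unique function that vanishes at the first vertex of each component and increases by $1$ along each arc. By Observation \ref{forest}, $|h_{X_j(y)}|<M$. For $x\in X_1(y)$ put
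\[
\varphi(x,y)=\frac1J\sum_{j=2}^{J+1}h_{X_j(y)}(x).
\]
We define a colouring $\Psi$ of $G\times H$ with two disjoint sets of colours.
\begin{enumerate}
\item[(A)] Suppose that $x\notin X_1(y)$, and let $w=w(x)$. Then $w\notin U_1(y)$, so there is a least $i\in[s]$ with $w|_i\notin U_0(y)$. The map $y$ is nonzero and has a constant sign $\sigma$ on the block of $w|_i$. Put $\Psi(x,y)=(w_i\bmod2,\ \sigma)$.
\item[(B)] Suppose that $x\in X_1(y)$. Put $\Psi(x,y)=\lfloor\frac32\varphi(x,y)\rfloor\bmod3$.
\end{enumerate}
Rule (A) uses four colours and rule (B) uses three. Let $xx'\in E(G)$ and $yy'\in E(H)$. We must show that $\Psi(x,y)\ne\Psi(x',y')$, and we may assume that the same rule colours both pairs.

\medskip
\noindent{\bf Case 1} Both pairs are coloured by (A).

Let $w=w(x)$ and $w'=w(x')$, and let $l$ be the level of the edge $xx'$. Let $i,\sigma$ and $i',\sigma'$ be the indices and signs used for $(x,y)$ and $(x',y')$. Since $x$ is not touched by $U_1(y)$, we have $w'|_l\notin U_1(y)$. By Observation \ref{stable}, $w'|_l\notin U_0(y')$, so $i'\le l$. By symmetry, $i\le l$.

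If $i=i'=l$, then the colours differ, because $w_l$ and $w'_l$ have different parities. Otherwise we may assume that $i<l$. Then $w'$ lies in the block of $w|_i$, so $y(w')$ is nonzero and has sign $\sigma$. Also $y'(w')$ is nonzero and has sign $\sigma'$. As $|y(w')+y'(w')|\le1$, we get $\sigma\ne\sigma'$.

\medskip
\noindent{\bf Case 2} Both pairs are coloured by (B).

By symmetry we may assume that the edge is oriented from $x$ to $x'$. We have $x\in X_1(y)$ and $x'\in X_1(y')\subseteq X_2(y)$. Hence
\[
h_{X_j(y)}(x')-h_{X_j(y)}(x)=1\qquad(2\le j\le J+1).
\]
By Observation \ref{stable}, $h_{X_j(y')}(x')=h_{X_j(y)}(x')$ for all but at most $2m$ of these $j$. For the exceptional $j$, the two numbers differ by less than $2M$. Therefore
\[
|\varphi(x',y')-\varphi(x,y)-1|\le\frac{4mM}J=\frac13 .
\]
Thus $\varphi(x',y')-\varphi(x,y)$ has distance at least $2/3$ from every even integer. If the two pairs had the same colour, then its distance from some even integer would be less than $2/3$. So $\Psi$ is a proper $7$-colouring.
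\end{proof}

Theorem \ref{main} is the case $m=n$ and $s=\lceil\log n\rceil+2$. For large $N$, the choice $n=\lfloor\log N/(C(\log\log N)^2)\rfloor$ gives graphs on at most $N$ vertices, so $\rho(N)\ge n/7$. Together with Lemma \ref{lower}(a), this proves Corollary \ref{cor}.

\section{Remarks and questions}

(1) Two functions measure the failure of Conjecture \ref{conj} without regard to order. They are the Poljak--R\"odl function \cite{PR} and its variant from \cite{Zfrac,Zsmall}:
\begin{align*}
f(n)&=\min\{\chi(G\times H):\chi(G),\chi(H)\ge n\},\\
\psi(n)&=\min\{\chi(G\times H):\chi_f(G),\chi(H)\ge n\}.
\end{align*}
Zhu \cite{Zsmall} asked whether $\psi$ is bounded. Theorem \ref{main} gives $f(n)\le\psi(n)\le7$. It does not recover the exact value $f(n)=4$ for $n\ge4$, which follows from \cite{ES,R}.

\begin{question}
Are there $N$-vertex graphs $G$ and $H$ with $\chi(G\times H)=4$ and $\chi(G),\chi(H)\ge(\log N)^{1-o(1)}$?
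\end{question}

\bigskip
\noindent
(2) The \emph{vector chromatic number} $\chi_{\rm vec}(G)$ of a graph with at least one edge is the least $t>1$ for which there are unit vectors $u_x$ with $\langle u_x,u_{x'}\rangle\le-1/(t-1)$ on all edges $xx'$. It lies between the clique number and $\chi_f$, and it satisfies Hedetniemi's identity \cite{GRRSV}. Theorem \ref{main} extends to this parameter. We use Grothendieck's inequality in the way it is applied to sparse random graphs in \cite{GV}.

\begin{theorem}\label{vector}
Theorem \ref{main} remains true with the additional requirement $\chi_{\rm vec}(G)\ge n$.
\end{theorem}

\begin{proof}
Let $s\ge8$ and $D=2^s$, and return to the proof of Lemma \ref{G}. Let $\xi(x,x')$ be the indicator of the event $xx'\in E(F)$. All sums below are over unordered pairs of distinct elements of $V$. By (\ref{clique}), $\sum p(x,x')\le D^2v/2$.

For fixed $a,b\in\{-1,1\}^V$, the sum
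\[
\sum\bigl(\xi(x,x')-p(x,x')\bigr)\frac{a_xb_{x'}+a_{x'}b_x}2
\]
has independent terms of mean zero and absolute value at most $1$. Its variance is at most $D^2v/2$. By Bernstein's inequality, it exceeds $2Dv$ in absolute value with probability at most $2e^{-2v}$. Since $2\cdot4^ve^{-2v}+(2/e)^v<1/2$, we may choose $F$ in Lemma \ref{G} so that this happens for no $a,b$.

Grothendieck's inequality says that the maximum of a real bilinear form over signs grows by a factor less than $2$ when products of signs are replaced by inner products of vectors of length at most $1$. Hence, for all such vectors $u_x$,
\begin{equation}\label{groth}
\Bigl|\sum\bigl(\xi(x,x')-p(x,x')\bigr)\langle u_x,u_{x'}\rangle\Bigr|\le4Dv .
\end{equation}

We apply this twice, each time with $u_x=0$ outside $V(G)$. First give all vertices of $G$ the same unit vector. Since $\mathbb E|K\cap V(G)|\ge3D/4$, equation (\ref{clique}) and convexity give
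\[
|E(G)|\ge v\binom{3D/4}2-4Dv\ge\frac{D^2v}4 .
\]
Now take arbitrary unit vectors on $V(G)$. As $\|\sum_{x\in K}u_x\|^2\ge0$, the inner products over the pairs in $K$ sum to at least $-D/2$. By (\ref{clique}) and (\ref{groth}), the inner products over the edges of $G$ sum to at least $-9Dv/2$. So some edge has inner product at least $-18/D$, and $\chi_{\rm vec}(G)>D/18$. It suffices to take $m=n$ and $s=\lceil\log n\rceil+8$ in Theorem \ref{general}.
\end{proof}

The clique number cannot take the place of $\chi_{\rm vec}$ here. By a well-known argument, a proper $c$-colouring of $K_{c+1}\times H$ yields one of $H$: give $y$ a colour that occurs twice on $V(K_{c+1})\times\{y\}$.

\bigskip
\noindent
(3) The construction also applies to products with many colours. Let $H^{(k)}$ consist of $k$ copies of $H$, with all edges between different copies. Then $\chi(H^{(k)})=k\chi(H)$ and $\chi(G\times H^{(k)})\le7k$. Taking $s=\lceil\log(km)\rceil+2$, we obtain two graphs of chromatic number at least $km$ on $2^{O(m\log^2(km))}$ vertices whose product is $7k$-colourable. In particular, for each fixed $r$ and all large $c$, there is a $c$-colourable product whose factors have chromatic number at least $rc$ and only $c^{O(\log c)}$ vertices.

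\bigskip
\noindent
(4) Corollary \ref{cor} leaves a gap of order $(\log\log N)^2$. Lemma \ref{lower}(b) shows that part of it is unavoidable for constructions like ours, because it implies
\[
\frac{\min\{\chi_f(G),\chi(H)\}}{\chi(G\times H)}=O\!\left(\frac{\log N}{\log\log N}\right).
\]
By the same lemma, a pair with ratio $\Omega(\log N)$ in the definition of $\rho$ would need both fractional chromatic numbers to be $O(\chi(G\times H))$.

\begin{question}
Is $\rho(N)=o(\log N)$?
\end{question}

\end{document}
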